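\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Grass}{Grass}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Un}{U}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Zl}{\mathbb{Z}_\ell}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
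\newcommand{\LL}{\mathcal{L}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Sh}{\mathcal{S}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\RG}{R\Gamma}

\begin{document}

\title[On an Integral Jacquet--Langlands Correspondence]{On an Integral Jacquet--Langlands Correspondence\\for Unitary Shimura Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare the Shimura varieties of unitary groups in $n=2m$ variables that agree at all finite places and have different signatures. The level is assumed to be special parahoric above one odd ramified prime $p$. For every prime $\ell\neq p$, we show that as the signature varies at a real place, the cohomology complexes with $\Zl$-coefficients are direct sums of shifts of the same Hecke modules. Which of these occur is decided by binomial coefficients modulo $\ell$. For $\ell>m$, it follows that the whole cohomology in signature $(r+2,s-2)$, where $2\le s\le r$, is a Hecke-equivariant direct summand of the cohomology in signature $(r,s)$. This includes all degrees, all torsion classes, and the Eisenstein part.
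\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\subsection*{Motivation and Main Results}
A principal reason to construct integral models of Shimura varieties, and to study their singularities by means of local models \cite{RZ}, is to obtain information on cohomology. For a unitary group at a ramified prime, Pappas \cite{P} found that the obvious moduli problem is usually not flat. The cause is that the two embeddings of the quadratic extension become congruent, so that the signature cannot be read off in characteristic $p$. Much work has gone into removing the superfluous part of the special fiber and describing what remains. For special parahoric level, Pappas and Rapoport \cite{PR} and Arzdorf \cite{A} proved that the flat closure has a reduced and normal special fiber. For recent work on equations, see Luo \cite{L}.

In this paper we make use of the loss of the signature. It places the reductions of Shimura varieties of different dimensions inside one scheme, where their cohomology can be compared. With complex coefficients, such a comparison is an instance of the Jacquet--Langlands correspondence and is accessible by the trace formula. The trace formula does not give maps between integral cohomology groups, however. The extension of the correspondence to torsion classes is a well-known problem, studied for hyperbolic $3$-manifolds by Calegari and Venkatesh \cite{CV}.

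Let $F$ be a CM field with maximal totally real subfield $F_0$, and let $V$ be a hermitian space over $F$ of dimension $n=2m$. We fix a real place $\tau$ of $F_0$. Let $V_s$ be the hermitian space that has signature $(n-s,s)$ at $\tau$ and is isomorphic to $V$ at all other places. It exists for all $0\le s\le n$ of one parity, which we call \emph{admissible}. The groups $\Un(V_s)$ have the same finite adelic points, so one level $K=K_pK^p$ defines a Shimura variety $X_s$ for every admissible $s$. The subgroup $K^p$ is only required to be small enough, while at $p$ we assume:
\begin{enumerate}
\item[(H)] The prime $p$ is odd and unramified in $F_0$, and some place of $F_0$ above $p$ ramifies in $F$. The group $K_p$ is the stabilizer of a lattice that is selfdual at the unramified places above $p$ and $\pi$-modular at the ramified ones.
\end{enumerate}
At a ramified place this is the special parahoric with index set $\{m\}$ in \cite{PR,A}. For a prime $\ell$, we set
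\[
J_\ell(s):=\Bigl\{j;\ 0\le j\le\min(s,n-s),\ j\equiv s\bmod 2,\ \ell\nmid\binom{m-j}{(s-j)/2}\Bigr\}
\]
and $c(s,j):=(s-j)(n-s-j)=\dim X_s-\dim X_j$.

\begin{thm}[main theorem, cf.\ Thm.~\ref{thm:main}]\label{thm:intro:main}
Assume \textup{(H)}, and let $\ell\neq p$ be a prime. There are complexes of $\Zl$-modules $P_j$ with an action of the Hecke operators away from $p$, independent of $s$, and Hecke-equivariant isomorphisms
\[
\RG(X_s,\Zl)\cong\bigoplus_{j\in J_\ell(s)}P_j[-c(s,j)]
\]
for all admissible $s$. The same holds for cohomology with compact support.
\end{thm}

For $\ell>m$, the condition on binomial coefficients is empty. Since $\tau$ is arbitrary, we get the following transfer.

\begin{cor}[cf.\ Cor.~\ref{cor:summand}]\label{cor:intro}
Assume \textup{(H)}, and let $\ell>m$, $\ell\neq p$. Let $V'$ be isomorphic to $V$ at all finite places. Suppose that at each real place the Witt index of $V$ exceeds that of $V'$ by an even number $\ge0$. Let $X$ and $X'$ be the Shimura varieties, of dimensions $d$ and $d'$. Then, for every $q\in\ZZ$, the Hecke module $H^{d'+q}(X',\Zl)$ is a direct summand of $H^{d+q}(X,\Zl)$.
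\end{cor}

These are statements on the singular cohomology of locally symmetric spaces. They involve no localization at a maximal ideal of the Hecke algebra and no hypothesis on Galois representations. They pass to completed cohomology as well. We do not treat odd $n$, the prime $\ell=p$, or other levels at $p$.

The main theorem is reduced to a statement on the nearby cycles $\Psi_s$ of the local model of signature $(n-s,s)$. All these complexes live on one variety, which has strata $O_0,\dots,O_m$. We determine them in two steps.

\begin{thm}[first step, cf.\ Thm.~\ref{thm:stalks}]
The stalks and costalks of $\Psi_s$ along $O_j$ are free and concentrated in even degrees. If they are nonzero, then the natural map between them vanishes outside degree $c(s,j)$, where it is multiplication by $\binom{m-j}{(s-j)/2}$ on a free module of rank one.
\end{thm}

\begin{thm}[second step, cf.\ Thm.~\ref{thm:decomposition}]\label{thm:intro:second}
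There are indecomposable complexes $\E_0,\dots,\E_m$ such that $\Psi_s\cong\bigoplus_{j\in J_\ell(s)}\E_j[-c(s,j)]$ for all $s$.
\end{thm}

In the first step, we show that the Milnor fibers have the cohomology of tangent bundles of quaternionic Grassmannians. The binomial coefficients arise as Euler characteristics. The semistable model used for this is of the kind constructed by Faltings \cite{F}. The second step follows from the first by the method of parity sheaves of Juteau, Mautner, and Williamson \cite{JMW}.

With rational coefficients, the decomposition of $\Psi_s$ is due to Zhu \cite{Z}; see also Pappas and Zhu \cite{PZ}. It reflects the restriction of the $s$th exterior power from $\GL_n$ to $\Sp_n$. An integral Satake equivalence for ramified groups in equal characteristic is due to Achar, Louren\c{c}o, Richarz, and Riche \cite{ALRR}. From that point of view, Thm.~\ref{thm:intro:second} is a geometric counterpart of the modular Howe duality of Adamovich and Rybnikov \cite{AR}. Our proof does not use a Satake equivalence. The idea of realizing Jacquet--Langlands transfers by finding one Shimura variety in the special fiber of another goes back to Serre and Ribet. At unramified primes it was developed by Helm \cite{H}, Tian and Xiao \cite{TX}, and Xiao and Zhu \cite{XZ}. There the intersection matrices have Hecke operators as entries, and their nondegeneracy is in general a condition on Satake parameters. At a ramified special prime the intersection numbers are constants, which is why no such condition appears above.

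\subsection*{Structure}
Section~\ref{sec:models} introduces the local and global models, with no condition on the signature. In Section~\ref{sec:main} we derive the main theorem from the second step. The two steps are carried out in Sections~\ref{sec:stalks} and~\ref{sec:decomposition}. Section~\ref{sec:consequences} contains Cor.~\ref{cor:intro} and further consequences.

\section{Definition of the Models}\label{sec:models}
Let $p$ be an odd prime and $k$ an algebraic closure of $\mathbb{F}_p$. We write $\breve{\ZZ}_p$ for the ring of Witt vectors of $k$ and set $\OO:=\breve{\ZZ}_p[\sqrt p]$. Every element of $\breve{\ZZ}_p$ of valuation $0$ or $1$ is a square in $\OO$. Throughout, $n=2m$ is even and $\ell\neq p$ is a prime.

\subsection{Standard Module}
Let $\varpi\in\OO$ be a uniformizer or a unit. We equip $R:=\OO[\Pi]/(\Pi^2-\varpi^2)$ with the involution $\Pi\mapsto-\Pi$. Let $W=\OO^n$ carry a perfect alternating form $\omega$, and set
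\[
\Lambda:=W\otimes_\OO R=W\oplus\Pi W\;.
\]
We extend $\omega$ to a skew-hermitian form $h$ on $\Lambda$, linear in the first variable. The coefficient of $\Pi$ in $h$ is the perfect symmetric form
\begin{equation}\label{eq:form}
(x+\Pi y,\,x'+\Pi y')=\omega(y,x')+\omega(y',x)\;,
\end{equation}
for which $\Pi$ is skew-adjoint. One recovers $h$ by $h(u,v)=(\Pi u,v)+\Pi\,(u,v)$.

Let $\G$ be the automorphism group scheme of $(\Lambda,h)$ over $\OO$. We use the following special case of \cite[Thm.~3.16]{RZ}: the group $\G$ is smooth, and every locally free $R\otimes\OO_S$-module of rank $n$ with a perfect skew-hermitian form is, \'etale locally on $S$, isomorphic to $\Lambda\otimes\OO_S$. (Where $\varpi$ is invertible, such a module is just the sum of a vector bundle and its dual.)

The special fiber $\G_k$ is connected. If $\varpi$ is a unit, it is $\GL_n$. Otherwise
\begin{equation}\label{eq:group}
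\G_k=\Sp(W_k)\ltimes\{1+\Pi T;\ T\in\End(W_k)\ \text{selfadjoint for}\ \omega\}\;.
\end{equation}

\subsection{Local Models}
Let $N=N^{(n)}$ be the projective $\OO$-scheme whose $S$-valued points are the subbundles $\F\subset\Lambda\otimes\OO_S$ such that
\[
\Pi\F\subset\F\;,\qquad\F=\F^\perp\ \text{with respect to \eqref{eq:form}}\;.
\]
After inverting $\varpi$, the module $\Lambda$ is the sum of the two eigenspaces of $\Pi$, which are isotropic and dual to each other. Then $\F$ is determined by its $\varpi$-eigenspace, which is arbitrary. Hence the generic fiber of $N$ is the disjoint union of the Grassmannians $\Grass_{s,n}$ for $0\le s\le n$. We denote the closure of $\Grass_{s,n}$ in $N$ by $M_s=M_s^{(n)}$, and we let $M_s$ be empty for other values of $s$. The group $\G$ acts on $N$ and preserves each $M_s$.

If $\varpi$ is a unit, the $M_s$ are smooth and disjoint. If $\varpi$ is a uniformizer, $M_s$ is the local model of \cite{PR,A} for the index set $\{m\}$, and different $M_s$ may meet in the special fiber. We will not need equations for $M_s$.

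\subsection{Nearby Cycles}\label{ssec:nearby}
For a scheme of finite type over $\OO$, we denote by $R\Psi$ the functor of nearby cycles, from the geometric generic fiber to the special fiber. It commutes with smooth pullback, proper pushforward, Verdier duality, and external tensor products, and it preserves perversity \cite[sect.~4]{I}. We omit Tate twists. We write
\[
\Psi_s\in D^b_c(N_k,\Zl)
\]
for the nearby cycles of the constant sheaf $\Zl$ on $M_s$, extended by zero to $N_k$.

\subsection{Shimura Varieties}
Let $F/F_0$, $V$, and $\tau$ be as in the introduction, and let $\phi$ be the hermitian form on $V$. We choose $\pi\in\OO_F$ with $\bar\pi=-\pi$ that is a uniformizer at the ramified places above $p$ and a unit at the other places above $p$. Then $\OO_F\otimes\ZZ_p=(\OO_{F_0}\otimes\ZZ_p)[\pi]$. The condition on the lattice $L_p\subset V\otimes\QQ_p$ in (H) is that its dual with respect to $\phi$ equals $\pi^{-1}L_p$. This is also the dual with respect to the alternating form $\psi:=\Tr_{F/\QQ}(\pi^{-1}\phi)$. Hermitian lattices of rank $n$ with this property are all isometric \cite{J}.

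A hermitian space over $F$ is determined by its localizations. Changing $s$ by two does not change the sign of the determinant, so the space $V_s$ exists exactly when $s$ has the same parity as the number of negative squares of $V$ at $\tau$. We fix identifications $V_s\otimes\A_f\cong V\otimes\A_f$ and write $G_p\times G^p$ for the unitary group of this module. Let $K_p\subset G_p$ be the stabilizer of $L_p$. Let $K^p\subset G^p$ be a compact open subgroup that is contained in a principal congruence subgroup of level $\ge3$ prime to $p$. With $D_s$ the symmetric domain of $\Un(V_s)$, we set
\[
X_s:=\Un(V_s)(F_0)\backslash\bigl(D_s\times(G_p\times G^p)/K_pK^p\bigr)\;,\qquad d_s:=\dim X_s\;.
\]
The difference $d_s-s(n-s)$ does not depend on $s$.

An element $g\in G^p$ and a subgroup $K_1^p\subset gK^pg^{-1}$ define a finite covering map from level $K_1^p$ to level $K^p$. We call a family of morphisms in $D(\Zl)$, one for each $K^p$, \emph{Hecke-equivariant} if it commutes with pullback and trace along all these maps. It then commutes with all Hecke operators $[K^pgK^p]$.

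\subsection{Moduli Scheme}
We identify $\CC$ with an algebraic closure of the fraction field of $\OO$, in such a way that $\tau$ induces a place of $F_0$ above $p$ that ramifies in $F$. This also trivializes $\A_f^p(1)$ over $\OO$. We consider the following data over an $\OO$-scheme $S$, up to prime-to-$p$ isogeny:
\begin{enumerate}
\item[(S1)] an abelian scheme $A$ of relative dimension $n[F_0:\QQ]$ with an action of $\OO_F\otimes\ZZ_{(p)}$;
\item[(S2)] a polarization $\lambda$ whose Rosati involution is complex conjugation on $F$, such that $\lambda\circ\pi^{-1}$ is a prime-to-$p$ quasi-isogeny;
\item[(S3)] a $K^p$-orbit of $F$-linear isometries of $(V\otimes\A_f^p,\psi)$ with the rational prime-to-$p$ Tate module of $A$.
\end{enumerate}
Isogenies are required to preserve $\lambda$ exactly. There is \emph{no} condition on the Lie algebra. The usual proof of representability \cite[sect.~5]{K} does not use such a condition, and so we obtain a quasi-projective $\OO$-scheme $\Sh$.

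For a point of $\Sh(\CC)$, the homology $H_1(A,\QQ)$ is a hermitian space. It is isomorphic to $V$ at the places above $p$ by (S2) and at the other finite places by (S3). Thus $\Sh(\CC)$ is the disjoint union of the Shimura varieties of all hermitian spaces that agree with $V$ at the finite places. In particular, each $X_s$ is an open and closed subset, defined by the signature. Let $\Sh_s\subset\Sh$ be the closure of the corresponding part of the generic fiber, and let
\[
\Phi_s\in D^b_c(\Sh_k,\Zl)
\]
be the nearby cycles of $\Zl$ on $\Sh_s$, extended by zero. The complex $\Phi_s[d_s]$ is perverse.

\begin{lem}\label{lem:basechange}
There are Hecke-equivariant isomorphisms $\RG(X_s,\Zl)\cong\RG(\Sh_k,\Phi_s)$ and $\RG_c(X_s,\Zl)\cong\RG_c(\Sh_k,\Phi_s)$.
\end{lem}

\begin{proof}
The natural maps between the two sides are Hecke-equivariant, because the maps between different levels $K^p$ are finite \'etale over $\OO$. If $\Sh_s$ is proper, they are isomorphisms by proper base change.

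In general, we use a theorem of Lan and Stroh \cite[Cor.~5.20, case (Nm)]{LS}. It states that these maps are isomorphisms for the model of a PEL Shimura variety of neat level that is obtained by normalizing a Siegel moduli scheme with good reduction. By descent along a finite \'etale Galois covering, we may assume that $K^p$ is a principal congruence subgroup. Then $X_s$ is open and closed in a PEL Shimura variety, and $\Sh_s$ is finite over such a Siegel scheme by means of $A\mapsto(A\times A^\vee)^4$. The assertion passes to open and closed subsets of the generic fiber. It is also unaffected by a finite morphism that is an isomorphism on generic fibers, such as a normalization. Hence it holds for $\Sh_s$.
\end{proof}

\subsection{Local Model Diagram}
The real places $\sigma$ of $F_0$ are now embeddings of $\OO_{F_0}$ into $\breve{\ZZ}_p$. For each of them, we choose a square root $\varpi_\sigma\in\OO$ of $\sigma(\pi^2)$ and form the corresponding objects $\Lambda_\sigma$, $\G_\sigma$, and $N_\sigma$. Note that $\varpi_\tau$ is a uniformizer. From now on, objects without a subscript refer to $\tau$.

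The de Rham homology of $A$ is the direct sum of its $\sigma$-components. Each of them is locally free of rank $n$ over $\OO_S[\Pi]/(\Pi^2-\varpi_\sigma^2)$, with $\Pi$ acting as $\pi$. The antisymmetric quasi-isogeny $\lambda\circ\pi^{-1}$ endows it with a perfect symmetric form for which $\Pi$ is skew-adjoint. Let $\tilde\Sh$ parametrize isomorphisms of these components with the $\Lambda_\sigma\otimes\OO_S$. The Hodge filtration gives a diagram
\[
\Sh\xleftarrow{\ \alpha\ }\tilde\Sh\xrightarrow{\ \beta\ }N\times N'\;,\qquad N':=\prod_{\sigma\neq\tau}N_\sigma\;.
\]
Here $\alpha$ is a torsor under $\prod_\sigma\G_\sigma$. By the theorems of Serre--Tate and Grothendieck--Messing, lifting (S1)--(S3) along a square-zero thickening is the same as lifting the Hodge filtration to a $\Pi$-stable isotropic subbundle. Therefore $\beta$ is smooth; cf.\ \cite[ch.~3]{RZ} and \cite[Thm.~2.2]{P}.

We choose the sign of $\varpi_\tau$ so that $X_s$ corresponds to $\Grass_{s,n}$. Let $M'\subset N'$ be the product of the local models for the signatures of $V$ at the places $\sigma\neq\tau$, and let $\Psi'$ be its complex of nearby cycles. Since flat closure commutes with smooth base change, we have $\alpha^{-1}(\Sh_s)=\beta^{-1}(M_s\times M')$. Consequently,
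\begin{equation}\label{eq:diagram}
\alpha^*\Phi_s\cong\beta^*(\Psi_s\boxtimes\Psi')\;.
\end{equation}
Neither $\alpha$, nor $\beta$, nor $\Psi'$ depends on $s$.

\section{Variation of the Signature}\label{sec:main}

\begin{thm}[main theorem]\label{thm:main}
Assume \textup{(H)}, and let $\ell\neq p$. For each admissible $j\le m$ there is a Hecke-equivariant direct summand $P_j$ of $\RG(X_j,\Zl)$, such that for all admissible $s$ there is a Hecke-equivariant isomorphism
\[
\RG(X_s,\Zl)\cong\bigoplus_{j\in J_\ell(s)}P_j[-c(s,j)]\;.
\]
The analogous statement holds for $\RG_c$.
\end{thm}

\begin{proof}
We abbreviate $\Psi_s^\natural:=\Psi_s[s(n-s)]$ and $\Phi_s^\natural:=\Phi_s[d_s]$.

The functor $\alpha^*$ is fully faithful on perverse sheaves on $\Sh_k$ \cite[Prop.~4.2.5]{BBD}. Indeed, for perverse $\K$ and $\LL$, the complex $R\mathcal{H}om(\K,\LL)$ lies in degrees $\ge0$, so $\Hom(\K,\LL)$ is the group of sections of its zeroth cohomology sheaf. The formation of this sheaf commutes with smooth pullback. Its sections do not change under $\alpha^*$, since $\alpha$ is smooth and surjective with connected fibers.

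By \eqref{eq:diagram}, it follows that for admissible $j$ and $s$, each morphism $u:\Psi_j^\natural\to\Psi_s^\natural$ determines a unique morphism
\[
\tilde u:\Phi_j^\natural\to\Phi_s^\natural
\]
whose pullback under $\alpha$ is the appropriate shift of $\beta^*(u\boxtimes\mathrm{id})$. The assignment $u\mapsto\tilde u$ respects sums, compositions, and identities. The maps between different levels $K^p$ change only the datum (S3). Hence $\tilde\Sh$ pulls back along them, compatibly with $\beta$. By uniqueness, $\tilde u$ pulls back to $\tilde u$. The morphism that $\tilde u$ induces on $\RG(\Sh_k,-)$ or $\RG_c(\Sh_k,-)$ is therefore Hecke-equivariant.

We now apply Thm.~\ref{thm:decomposition}, which is proved in the next two sections. Since $j\in J_\ell(j)$ for $j\le m$, it provides an idempotent $e_j$ of $\Psi_j^\natural$ with image $\E_j[j(n-j)]$. Since $c(s,j)=s(n-s)-j(n-j)$, it further provides morphisms $a_j:\Psi_j^\natural\to\Psi_s^\natural$ and $b_j:\Psi_s^\natural\to\Psi_j^\natural$, for $j\in J_\ell(s)$, with
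\[
a_je_j=a_j\;,\qquad e_jb_j=b_j\;,\qquad b_ia_j=\delta_{i,j}\,e_j\;,\qquad\sum_{j}a_jb_j=\mathrm{id}\;.
\]
If $s$ is admissible, then so are all $j\in J_\ell(s)$, and the same relations hold for $\tilde e_j$, $\tilde a_j$, and $\tilde b_j$. We define $P_j$ to be the cohomology complex of the image of $\tilde e_j$ in $\Phi_j$. It does not depend on $s$, and the theorem follows from Lem.~\ref{lem:basechange}.
\end{proof}

\section{Stalks of the Nearby Cycles}\label{sec:stalks}
In this section and the next, $\varpi$ is a uniformizer. For $0\le j\le m$, let $O_j\subset N_k$ be the reduced locus on which $\Pi|\F$ has rank $j$, and let $i_j$ be its inclusion. These strata cover $N_k$, because $\Pi^2=0$ over $k$. The union $O_{\ge j}$ of the strata with index $\ge j$ is open, and $O_j$ is closed in it.

\begin{thm}[first step]\label{thm:stalks}
If $j>\min(s,n-s)$ or $j\not\equiv s\bmod 2$, then $M_s$ does not meet $O_j$. Otherwise, the cohomology sheaves of $i_j^*\Psi_s$ and $i_j^!\Psi_s$ are constant and free over $\Zl$, and they vanish in odd degrees. With $c:=c(s,j)$, the former vanish in degrees $>c$ and the latter in degrees $<c$. In degree $c$ both have rank one, and the natural map
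\[
\HH^c(i_j^!\Psi_s)\to\HH^c(i_j^*\Psi_s)
\]
is, in suitable bases, multiplication by $\binom{m-j}{(s-j)/2}$.
\end{thm}

The proof occupies the rest of this section.

\subsection{The Strata}
\begin{lem}\label{lem:strata}
The stratum $O_j$ is a vector bundle over the Grassmannian of isotropic subspaces of dimension $j$ in $W_k$. In particular, it is connected and $H^q(O_j,\Zl)=0$ for odd $q$. The group $\G_k$ acts on $O_j$ transitively, with connected stabilizers.
\end{lem}

\begin{proof}
For $\F\in O_j$, let $B\subset W_k$ be the image of $\F$ under the projection along $\Pi W_k$. It has dimension $j$, since $\Pi\F=\Pi B$. From $\F=\F^\perp$ we get $\F\cap\Pi W_k=\Pi B^\perp$. Stability under $\Pi$ thus means $B\subset B^\perp$. Given $B$, the subspace $\F$ is described by a linear map $f:B\to W_k/B^\perp$. By \eqref{eq:form}, it is isotropic exactly when the form $\omega(f\,\cdot\,,\cdot)$ on $B$ is alternating. This gives the first assertion.

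We now use \eqref{eq:group}. The symplectic group is transitive on the subspaces $B$. The element $1+\Pi T$ fixes $B$ and adds the form $\omega(T\,\cdot\,,\cdot)|_B$, which can be any alternating form on $B$. So the action is transitive. The stabilizer of a point with $f=0$ is the semidirect product of a parabolic subgroup and a vector group.
\end{proof}

\subsection{Reduction to the Worst Point}
The stratum $O_0$ consists of the single point $\Pi W_k$, called the worst point. We show that a point of $O_j$ looks like the worst point in $n-2j$ variables.

\begin{lem}\label{lem:slice}
For $x\in O_j(k)$, there are an $\OO$-scheme $Y$, a point $y\in Y(k)$, and smooth morphisms
\[
N^{(n)}\xleftarrow{\ f_1\ }Y\xrightarrow{\ f_2\ }N^{(n-2j)}
\]
such that $f_1(y)=x$, $f_1^{-1}(O_j)=f_2^{-1}(O_0)$, and $f_1^{-1}(M_s^{(n)})=f_2^{-1}(M_{s-j}^{(n-2j)})$ for all $s$.
\end{lem}

\begin{proof}
We call a tuple $(v_1,\dots,v_j)$ of sections of $\Lambda\otimes\OO_S$ a frame if the $2j$ sections $v_i$, $\Pi v_i$ are linearly independent in every fiber. They then span a free $R\otimes\OO_S$-module $L$. As \eqref{eq:form} is perfect, $h$ induces a surjection of $\Lambda\otimes\OO_S$ onto the conjugate dual of $L$. Since $2$ is invertible, it follows that the Gram matrix defines a smooth morphism from the scheme of frames to the affine space of skew-hermitian matrices. Hence the scheme $I$ of frames with $h(L,L)=0$ is smooth over $\OO$.

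Let $Y_0$ parametrize points $\F$ of $N^{(n)}$ together with a frame contained in $\F$. It is open in a vector bundle over $N^{(n)}$, hence smooth over $N^{(n)}$. There is a point above $x$, because $\Pi$ has rank $j$ on the subspace given by $x$. Since $\F$ is isotropic and $\Pi$-stable, $h$ vanishes on it, and we get a morphism $Y_0\to I$.

For a given frame in $I$, the subbundles $\F\supset L$ lie in $L^\perp$ and correspond to the $\Pi$-stable subbundles $\F'=\F'^\perp$ of $L^\perp/L$. This module is locally free of rank $n-2j$ over $R\otimes\OO_S$ and carries a perfect skew-hermitian form. So there is an \'etale covering $I'\to I$ with
\[
Y:=Y_0\times_II'\cong I'\times N^{(n-2j)}\;.
\]
Locally, $\F\cong L\oplus\F'$ as $R\otimes\OO_S$-modules. Thus, on the special fiber, the rank of $\Pi$ on $\F$ exceeds that on $\F'$ by $j$. On the generic fiber, the same holds for the rank of the $\varpi$-eigenspace. Taking flat closures completes the proof.
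\end{proof}

\subsection{Worst Point}\label{ssec:chart}
The subbundles $\F=\{Xy+\Pi y;\ y\in W\otimes\OO_S\}$ form an open neighborhood $U$ of the worst point $X=0$ in $N$. By \eqref{eq:form}, isotropy means that $X$ is selfadjoint for $\omega$. As $\Pi(Xy+\Pi y)=\varpi^2y+\Pi Xy$, stability means $X^2=\varpi^2$, and then $\Pi$ acts on $\F$ as $X$. We regard $U$ as a closed subscheme of the affine space $\End(W)$ and set $U_s:=U\cap M_s$.

The generic fiber of $U_s$ consists of the endomorphisms
\begin{equation}\label{eq:generic}
X=\varpi\,(2e-1)\;,
\end{equation}
with $e$ a selfadjoint idempotent of rank $s$. The image of $e$ is nondegenerate for $\omega$, so $U_s$ is empty if $s$ is odd. For $s=0$ and $s=n$ we have $U_s\cong\Spec\OO$, passing through the worst point.

Let now $s=2a$ with $0<a<m$. We denote by $H$ the $\OO$-scheme of selfadjoint idempotents of rank $2a$. It is the open subscheme of $\Grass_{2a}(W)$ on which $\omega$ is nondegenerate on the tautological subbundle $\T$, and it has relative dimension $c=4a(m-a)$. We write $0$ for the inclusion of the worst point.

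\begin{prp}\label{prp:worst}
There are isomorphisms $0^*\Psi_s\cong\RG(H(\CC),\Zl)$ and $0^!\Psi_s\cong\RG_c(H(\CC),\Zl)$, under which the natural map $0^!\Psi_s\to0^*\Psi_s$ becomes the map that forgets supports.
\end{prp}

We prove this in the next two subsections.

\subsection{Complete Alternating Forms}
\begin{lem}\label{lem:compactification}
There is a smooth projective $\OO$-scheme $\bar H$ that contains $H$ as the complement of a relative normal crossings divisor $D$, such that $2e-1$ extends to a nowhere vanishing section $\xi$ of $\End(W)\otimes\OO_{\bar H}(D)$.
\end{lem}

\begin{proof}
We recall the classical construction, starting with the affine space of alternating matrices of size $2a$. Let $J$ be the standard alternating matrix of size two. We claim that after $i$ blowups, equivariant for $\GL_{2a}$, the universal matrix is locally congruent to
\[
\diag(t_1J,\ t_1t_2J,\ \dots,\ t_1\cdots t_iJ,\ t_1\cdots t_iC)\;,
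\]
where $t_1,\dots,t_i$ and the entries of the alternating matrix $C$ above the diagonal are part of a system of smooth coordinates. This is clear for $i=0$. If it holds for $i$, then the ideal of Pfaffians of size $2i+2$ is the product of an invertible ideal and the ideal of entries of $C$. We blow it up. On a chart, $C=t_{i+1}C'$ with one entry of $C'$ equal to $1$. Splitting off the corresponding hyperbolic plane turns $C'$ into $\diag(J,C'')$. The entries of the Schur complement $C''$ can replace the corresponding entries of $C'$ as coordinates, which proves the claim for $i+1$.

The Gram matrix defines a smooth equivariant morphism from the frame bundle of $\T$ to the space of alternating matrices, since $\omega$ is perfect on $W$. We pull back the result of $a$ blowups and descend it to $\Grass_{2a}(W)$. This gives $\bar H$. Locally on it,
\[
\omega|_\T=\diag(t_1J,\dots,t_1\cdots t_aJ)\;,
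\]
and $D$ is defined by $t:=t_1\cdots t_a$.

The idempotent $e$ is the composite $W\to\T^\vee\to\T\to W$ of a surjection of bundles, the inverse of $\omega|_\T$, and the inclusion of a subbundle. The matrix $t\,(\omega|_\T)^{-1}$ is regular, and its last block is invertible. Hence $te$ is regular and nowhere zero. The section $t(2e-1)$ equals $2te$ along $D$ and is invertible off $D$, so it vanishes nowhere.
\end{proof}

\subsection{A Semistable Model}
\begin{proof}[Proof of Prop.~\ref{prp:worst}]
By means of $\xi$, the line bundle $\OO_{\bar H}(-D)$ is a subbundle of the trivial bundle with fiber $\End(W)$. Its total space is therefore proper over $\End(W)$. Let $\tilde U$ be the closed subscheme of the total space on which the function $\OO_{\bar H}(-D)\to\OO_{\bar H}$ takes the value $\varpi$. With $w$ a fiber coordinate, $\tilde U$ and its morphism to $\End(W)$ are locally given by
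\begin{equation}\label{eq:semistable}
w\,t_1\cdots t_a=\varpi\;,\qquad X=w\cdot t\,(2e-1)\;.
\end{equation}
Thus $\tilde U$ is semistable, and in particular flat. By \eqref{eq:generic}, we get a proper morphism $\tilde U\to U_s$ that is an isomorphism on generic fibers. Since $\xi$ vanishes nowhere, the fiber over the worst point is the component $Z:=\{w=0\}\cong\bar H_k$ of $\tilde U_k$.

Let $\tilde\Psi$ be the nearby cycles of $\Zl$ on $\tilde U$, and let $z:Z\to\tilde U_k$ and $\nu:H_k\to Z$ be the inclusions. Near $H_k$, the scheme $\tilde U$ is smooth and $Z$ is its whole special fiber. So $\nu^*z^*\tilde\Psi=\Zl$, and we claim that the adjunction map
\[
z^*\tilde\Psi\to R\nu_*\Zl
\]
is an isomorphism. At a point of $Z$, the cohomology of the stalk of $\tilde\Psi$ is the exterior algebra on the Kummer classes of $w$ and of those $t_i$ that vanish at the point, modulo the relation that their sum is zero \cite[exp.~I, Thm.~3.3]{SGA7}, \cite[sect.~3]{I}. It is thus the exterior algebra on the classes of these $t_i$. The cohomology of the stalk of $R\nu_*\Zl$ is the exterior algebra on the same classes, and the map respects Kummer classes and products. This proves the claim.

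By duality, $z^!\tilde\Psi\cong\nu_!\Zl$. The natural map $z^!\tilde\Psi\to z^*\tilde\Psi$ restricts to the identity on $H_k$. By adjunction, it is the canonical map $\nu_!\Zl\to R\nu_*\Zl$. Proper base change now identifies $0^!\Psi_s\to0^*\Psi_s$ with $\RG_c(H_k,\Zl)\to\RG(H_k,\Zl)$.

Finally, $H$ is the complement of a relative normal crossings divisor in a smooth proper scheme. Hence specialization identifies this map with the corresponding map for the geometric generic fiber \cite[Th.~finitude, appendice]{SGA4h}.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Thm.~\ref{thm:stalks}]
Suppose first that $j=0$. By sect.~\ref{ssec:chart}, only the case $s=2a$ with $0<a<m$ remains. The manifold
\[
H(\CC)=\Sp_{2m}(\CC)/\bigl(\Sp_{2a}(\CC)\times\Sp_{2m-2a}(\CC)\bigr)
\]
is the complexification of the Grassmannian $Q$ of quaternionic subspaces of dimension $a$ in $\mathbb{H}^m$. By the polar decomposition, it is diffeomorphic to the tangent bundle of $Q$. The manifold $Q$ has real dimension $c$ and a decomposition into $\binom ma$ cells, whose dimensions are divisible by four. We have
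\[
H^q(H(\CC),\ZZ)\cong H^q(Q,\ZZ)\;,\qquad H^q_c(H(\CC),\ZZ)\cong H^{q-c}(Q,\ZZ)\;,
\]
and forgetting supports is the cup product with the Euler class. For $q=c$, this is multiplication by $\chi(Q)=\binom ma$. The assertion for $j=0$ now follows from Prop.~\ref{prp:worst}.

For general $j$, we apply Lem.~\ref{lem:slice}. Nearby cycles and the functors $i^*$ and $i^!$ commute with smooth base change. Hence the cohomology sheaves in question are locally constant, and their stalks are those at the worst point for the pair $(n-2j,s-j)$. This gives every assertion except constancy.

The action map and the projection $\G\times N\to N$ are smooth, and the preimages of $M_s$ under the two maps agree. So the pullbacks of $\Psi_s$ are isomorphic, and each of our sheaves becomes constant after pullback along an orbit map $\G_k\to O_j$. By Lem.~\ref{lem:strata}, this map is open and surjective with connected fibers. It is therefore surjective on fundamental groups, and the sheaves are constant.
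\end{proof}

\section{Decomposition of the Nearby Cycles}\label{sec:decomposition}

\begin{thm}[second step]\label{thm:decomposition}
There are indecomposable objects $\E_0,\dots,\E_m$ of $D^b_c(N_k,\Zl)$ such that $\E_j|_{O_{\ge j}}$ is the constant sheaf $\Zl$ on $O_j$, and such that
\[
\Psi_s\cong\bigoplus_{j\in J_\ell(s)}\E_j[-c(s,j)]\qquad\text{for all}\ 0\le s\le n\;.
\]
\end{thm}

The three lemmas below are the arguments of \cite[sects.~2 and 3]{JMW}. That paper works over $\CC$, so we include the proofs.

\subsection{Even Complexes}
We call a complex $\K$ on $N_k$, or on some $O_{\ge j}$, \emph{even} if on every stratum the cohomology sheaves of its $*$-restriction and of its $!$-restriction are constant, free, and zero in odd degrees. Direct summands of even complexes are even. The complex $\Psi_s$ is even by Thm.~\ref{thm:stalks}. Since the strata have no odd cohomology, both restrictions of an even complex to a stratum are direct sums of even shifts of $\Zl$.

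\begin{lem}\label{lem:surjective}
For even complexes $\K$ and $\LL$ on $N_k$, the restriction map
\[
\Hom(\K,\LL)\to\Hom(\K|_{O_{\ge j}},\LL|_{O_{\ge j}})
\]
is surjective for every $j$.
\end{lem}

\begin{proof}
There is an exact sequence
\[
\Hom(\K|_{O_{\ge j}},\LL|_{O_{\ge j}})\to\Hom(\K|_{O_{\ge j+1}},\LL|_{O_{\ge j+1}})\to\Hom(i_j^*\K,\,i_j^!\LL[1])\;.
\]
The last term is a sum of odd cohomology groups of $O_j$, so it vanishes by Lem.~\ref{lem:strata}.
\end{proof}

\subsection{Indecomposable Complexes}
In $D^b_c(N_k,\Zl)$, idempotents split and the groups of morphisms are finitely generated over $\Zl$. Hence every object is a finite direct sum of objects with local endomorphism rings. By Lem.~\ref{lem:surjective}, the restriction of an indecomposable even complex to $O_{\ge j}$ is zero or again has a local endomorphism ring.

Let $\K$ be indecomposable and even, and let $j$ be maximal with $i_j^*\K\neq0$. Then $\K|_{O_{\ge j}}$ is supported on $O_j$ and indecomposable, so it is $\Zl[-q]$ for an even integer $q$. We call $(j,q)$ the \emph{type} of $\K$.

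\begin{lem}\label{lem:unique}
Indecomposable even complexes of the same type are isomorphic.
\end{lem}

\begin{proof}
By Lem.~\ref{lem:surjective}, mutually inverse isomorphisms over $O_{\ge j}$ extend to morphisms over $N_k$. Each of the two composites is an element of a local ring that maps to $1$ in a nonzero quotient. Both are therefore units.
\end{proof}

\subsection{Multiplicities}
For an even complex $\K$, let $\rho_{j,q}(\K)$ be the rank modulo $\ell$ of the natural map of constant sheaves
\[
\HH^q(i_j^!\K)\to\HH^q(i_j^*\K)\;.
\]

\begin{lem}\label{lem:multiplicity}
In a decomposition of $\K$ into indecomposable complexes, the number of summands of type $(j,q)$ is $\rho_{j,q}(\K)$.
\end{lem}

\begin{proof}
By additivity, we may assume that $\K$ is indecomposable, of type $(j',q')$. For $j\ge j'$, the assertion is clear from the definition of the type.

Let $j<j'$, and suppose that $\rho_{j,q}(\K)>0$. Both $i_j^!\K$ and $i_j^*\K$ are sums of shifts of $\Zl$. We can therefore find morphisms
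\[
\Zl[-q]\to i_j^!\K\to i_j^*\K\to\Zl[-q]\;,
\]
with the natural map in the middle, whose composite is a unit of $\Zl$. Since $O_j$ is closed in $O_{\ge j}$, adjunction shows that the complex $\Zl[-q]$ on $O_j$ is a direct summand of $\K|_{O_{\ge j}}$. But the latter is indecomposable and nonzero on $O_{j'}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:decomposition}]
By Thm.~\ref{thm:stalks}, we have $\rho_{j,q}(\Psi_s)=1$ if $j\in J_\ell(s)$ and $q=c(s,j)$, and $\rho_{j,q}(\Psi_s)=0$ otherwise. In particular, $\Psi_j$ has an indecomposable summand of type $(j,0)$ for each $j\le m$; we call it $\E_j$. The theorem now follows from Lem.~\ref{lem:unique} and Lem.~\ref{lem:multiplicity}.
\end{proof}

This also completes the proof of the main theorem.

\begin{rem}\label{rem:IC}
Let $\ell>m$, and let $O_i$ be a stratum of $M_j$ with $i<j$. It has codimension $c=c(j,i)$ in the special fiber. In degree $c$, the stalk and the costalk of $\Psi_j$ along $O_i$ have rank one, so they belong entirely to the summand $\E_i[-c]$. Thus the stalks of $\E_j$ lie in degrees $<c$ and its costalks in degrees $>c$. In other words, $\E_j$ is the integral intersection complex of the special fiber of $M_j$. For $F_0=\QQ$, it follows that $P_j$ is the integral intersection cohomology complex of the special fiber of $\Sh_j$.
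\end{rem}

\section{Consequences for Torsion and Completed Cohomology}\label{sec:consequences}
We keep hypothesis (H). Let $V'$ be a hermitian space that is isomorphic to $V$ at all finite places. We write $V'\preceq V$ if at each real place the Witt index of $V$ exceeds that of $V'$ by an even number $\ge0$. Let $X$ and $X'$ be the Shimura varieties of $V$ and $V'$, of dimensions $d$ and $d'$.

\subsection{Transfer of Torsion Classes}
\begin{cor}\label{cor:summand}
Let $V'\preceq V$, and let $\ell>m$, $\ell\neq p$. Then $\RG(X',\Zl)[d']$ is a Hecke-equivariant direct summand of $\RG(X,\Zl)[d]$, and likewise for $\RG_c$. In particular, the Hecke algebra acting faithfully on $H^*(X,\Zl)$ surjects onto the one acting faithfully on $H^*(X',\Zl)$.
\end{cor}

\begin{proof}
We can pass from $V$ to $V'$ by changing the signature at one real place $\tau$ at a time, each time by an even amount, so that the finite localizations stay the same. The main theorem applies at each step. Its proof uses an identification of $\CC$ with a $p$-adic field that depends on $\tau$, but its statement concerns only singular cohomology. For $\ell>m$, the set $J_\ell(s)$ consists of all $0\le j\le\min(s,n-s)$ with the parity of $s$. Hence $J_\ell(s')\subset J_\ell(s)$ at each step.
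\end{proof}

\begin{cor}\label{cor:integral}
Let $V'\preceq V$, and suppose that the level satisfies \textup{(H)} at two different primes and is contained in a principal congruence subgroup of level $\ge3$ prime to both. Then the abelian group $H^{d'+q}(X',\ZZ[1/m!])$ is isomorphic to a direct summand of $H^{d+q}(X,\ZZ[1/m!])$, for every $q$.
\end{cor}

\begin{proof}
Both groups are finitely generated over $\ZZ[1/m!]$. So it suffices to compare their ranks and their $\ell$-primary parts for $\ell>m$. For each $\ell$, we apply Cor.~\ref{cor:summand} at one of the two primes that is different from $\ell$.
\end{proof}

\begin{rem}
Suppose that $V$ is definite at all real places other than $\tau$ and that $s=1$ is admissible. Then $X_1$ is a union of ball quotients. The torsion subgroup of $H^2(X_1,\Zl)$ is dual to the $\ell$-power torsion in the abelianizations of the corresponding lattices in $\Un(n-1,1)$. For $\ell>m$, $\ell\neq p$, this group reappears with its Hecke action as a direct summand of $H^{2+(s-1)(n-s-1)}(X_s,\Zl)$, for every odd $s$.
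\end{rem}

\subsection{Definite Groups}
For the transfer from a definite group, the main theorem also gives a result at small primes $\ell$.

\begin{cor}\label{cor:definite}
Let $V'$ be totally definite, and let $V$ have signature $(n-2a_\sigma,2a_\sigma)$ at each real place $\sigma$. Suppose that $\ell\neq p$ divides none of the numbers $\binom{m}{a_\sigma}$. Then the module of $\Zl$-valued functions on the finite set $X'$ is a Hecke-equivariant direct summand of $\RG(X,\Zl)[d]$, and in particular of $H^d(X,\Zl)$.
\end{cor}

\begin{proof}
We again change one real place at a time. We have $J_\ell(0)=J_\ell(n)=\{0\}$, and $0\in J_\ell(2a)$ exactly when $\ell\nmid\binom ma$.
\end{proof}

\subsection{Completed Cohomology}
We fix the level away from $\ell$ and let the level $K_\ell$ at $\ell$ shrink. The completed cohomology
\[
\tilde H^q(X):=\varprojlim_b\ \varinjlim_{K_\ell}H^q(X,\ZZ/\ell^b)
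\]
carries an action of the $\ell$-adic group $\Un(V)(F_0\otimes\QQ_\ell)$ and of the Hecke operators away from $p\ell$.

\begin{cor}\label{cor:completed}
In the situation of Cor.~\ref{cor:summand} or Cor.~\ref{cor:definite}, the module $\tilde H^{d'+q}(X')$ is a direct summand of $\tilde H^{d+q}(X)$ for every $q$, compatibly with both actions.
\end{cor}

\begin{proof}
The inclusion and the retraction are morphisms in $D(\Zl)$, so they can be reduced modulo $\ell^b$. Being Hecke-equivariant, they commute with the transition maps of the tower and with the action of $G^p$ on it. Hence they pass to both limits.
\end{proof}

\end{document}
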